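# The $L^p$ Dirichlet problem for higher-order elliptic operators with rough self-adjoint coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the $L^p$ Dirichlet problem in $\mathbb R^{n+1}_+$ for uniformly elliptic operators of any order $2m$ with bounded measurable, self-adjoint, $t$-independent coefficients. The problem is well posed for $2<p<2n/(n-2)$. In contrast with the second-order and constant-coefficient theories, it can fail for $p=2$: we construct a real symmetric fourth-order operator in $\mathbb R^5_+$ for which the range is exactly $2<p<4$. We also prove the layer potential bounds on Lipschitz graph domains conjectured by Barton, Hofmann and Mayboroda, for uniformly elliptic coefficients, and solve the $L^2$ Neumann problem there.

## 1. Results

Let $\mathbb H=\mathbb R^n\times(0,\infty)$, with points $(x,t)$. We regard $\nabla^ku$ as a symmetric tensor and consider $L=(-1)^m\operatorname{div}_mA\nabla^m$, where

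$$A=A(x)\text{ is measurable},\qquad A=A^*,\qquad \Lambda^{-1}\le A\le\Lambda. \tag{1.1}$$

An *energy solution* is a weak solution of $Lu=0$ with $\nabla^mu\in L^2(\mathbb H)$. Its Dirichlet datum is $\operatorname{Tr}u=\nabla^{m-1}u|_{t=0}$.

Write $(F)_U$ for the mean of $F$ over $U$, and $Q(x,\ell)\subset\mathbb R^n$ for the cube with center $x$ and side $\ell$. Put $T(x,\ell)=Q(x,\ell)\times(0,\ell)$ and $W(x,\ell)=Q(x,\ell)\times(\ell/2,\ell)$, and

$$\tilde NF(x)=\sup_{\ell>0}(|F|^2)_{W(x,\ell)}^{1/2},\qquad \mathcal AF(x)=\Big(\iint_{|x-y|<t}|F|^2\frac{dy\,dt}{t^{n+1}}\Big)^{1/2}.$$

The Dirichlet and regularity estimates assert that, for all energy solutions,

$$(D)_p:\ \|\tilde N(\nabla^{m-1}u)\|_p\le C\|\operatorname{Tr}u\|_p,\qquad (R)_p:\ \|\tilde N(\nabla^mu)\|_p\le C\|\nabla_x\operatorname{Tr}u\|_p.$$

Let $W\!A^p$ and $W\!A^{1,p}$ be the closures of $\operatorname{Tr}C_c^\infty(\mathbb R^{n+1})$ in $L^p$ and $\dot W^{1,p}$.

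**Previous results.** For $m=1$, (1.1) implies $(D)_2$ and $(R)_2$ [JK, KP, AAM]. For real constant coefficients and any $m$, both hold on Lipschitz domains [PV]. For $\Delta^m$, Shen [Sh] extended $(D)_p$ there to $p<2n/(n-2)+\varepsilon$.

For $m\ge2$ and rough coefficients, Barton, Hofmann and Mayboroda [BHM1] set out to solve the Dirichlet and Neumann problems with $L^p$ data. They bounded the layer potentials in $\mathbb H$ and conjectured the same bounds on Lipschitz graph domains. The Neumann problem in $\mathbb H$ was then solved in [BHM2, BHM3, Ba]. The Dirichlet problem is left open in [BHM2, BHM3]. To my knowledge, it had been solved only for data of fractional smoothness (for example [MMS]) and for operators in a different, composition form [BM]. On Lipschitz domains the higher-order $L^2$ Neumann problem was known for $\Delta^2$ [Ve], but not for general constant coefficients [BHM3, §1.1].

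**New results.** Put $2^*=2n/(n-2)$ if $n\ge3$, and $2^*=\infty$ otherwise.

**Theorem A.** *Assume (1.1).*

1. *Let $2<p<2^*$. For each $f\in W\!A^p$ there is a solution $u$, unique modulo polynomials of degree $\le m-2$, such that $\tilde N(\nabla^{m-1}u)\in L^p$ and $(|\nabla^{m-1}u-f(x)|^2)_{W(x,\ell)}\to0$ as $\ell\to0$ for a.e. $x$. It satisfies*
$$\|\tilde N(\nabla^{m-1}u)\|_p+\|\mathcal A(t\nabla^mu)\|_p\le C\|f\|_p.$$
2. *Let $2-\varepsilon<p<2$, where $\varepsilon=\varepsilon(n,m,\Lambda)>0$. For each $f\in W\!A^{1,p}$ there is a solution $u$, unique modulo polynomials of degree $\le m-1$, with $\tilde N(\nabla^mu)\in L^p$ and $\nabla_x\operatorname{Tr}u=\nabla_xf$. It satisfies*
$$\|\tilde N(\nabla^mu)\|_p+\|\mathcal A(t\partial_t\nabla^mu)\|_p\le C\|\nabla_xf\|_p.$$

*These estimates also hold for all energy solutions, and $C=C(n,m,\Lambda,p)$.*

**Theorem B.** *For $n=4$ and $m=2$ there is a real $A$ satisfying (1.1), smooth and homogeneous of degree zero on $\mathbb R^4\setminus\{0\}$, such that for $1<p<\infty$, $(D)_p$ holds if and only if $2<p<4$. Moreover $(R)_2$ fails.*

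In the last theorem $\Sigma=\{t=\psi(x)\}$ is a Lipschitz graph. The functionals $\tilde N$ and $\mathcal A$ are taken on both sides of $\Sigma$, in the coordinates $(x,t-\psi(x))$.

**Theorem C.** *Let $A=A(x)$ satisfy $|A|\le\Lambda$ and $\operatorname{Re}A\ge\Lambda^{-1}$; systems are allowed. Let $g\in L^2(\Sigma)\cap\dot H^{-1/2}(\Sigma)$, and let $u\in\dot H^m(\mathbb R^{n+1}\setminus\Sigma)$ satisfy*

$$\int\langle A\nabla^mu,\nabla^m\varphi\rangle=\int_\Sigma\langle g,\nabla^{m-1}\varphi\rangle\qquad(\varphi\in C_c^\infty(\mathbb R^{n+1})).$$

*If $f$ is the jump of $\nabla^{m-1}u$ across $\Sigma$, then*

$$\|\tilde N(\nabla^mu)\|_2+\|\mathcal A(t\partial_t\nabla^mu)\|_2\le C(\|g\|_2+\|\nabla_{\tan}f\|_2).\tag{1.2}$$

*If also $A=A^*$ and $u=0$ below $\Sigma$, then $\|\nabla_{\tan}f\|_2\le C\|g\|_2$.*

The cases $f=0$ and $g=0$ are the single and double layer potentials. By density, the last assertion solves the $L^2$ Neumann problem above $\Sigma$, in particular for $\Delta^m$ with $A=I$.

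Our pointwise ellipticity is stronger than the Gårding inequality assumed in [BHM1]. We prove Theorem A only in the half-space, and its sharpness only for $n=4$, $m=2$.

**Method.** For $m\ge2$ the Rellich identity controls $\nabla^mu$ on the boundary but not the Neumann data, which involve higher derivatives. We show that rough coefficients homogenize at most locations and scales, with a Carleson bound on the error (§3). This controls the Neumann data by $\tilde N(\nabla^mu)$ (§4). We then view the Rellich identity as a martingale that is bounded below. Such a martingale has a maximal inequality in $L^{p/2}$ when $p<2$ (§5).

## 2. Preliminaries

Put $e(u)=\langle A\nabla^mu,\nabla^mu\rangle$, $\mathfrak a(u,\varphi)=\int_{\mathbb H}\langle A\nabla^mu,\nabla^m\varphi\rangle$, and $q=\nabla_x\operatorname{Tr}u$. We call $u$ *clamped* on $Q\subset\mathbb R^n$ if the traces of $\nabla^ku$, $k<m$, vanish on $Q$. We use the Caccioppoli inequality, in the interior and at a clamped boundary, and the fact that $\partial_tu$ is a solution whenever $u$ is. We write $M$ for the Hardy–Littlewood maximal operator and $M_rF=(M|F|^r)^{1/r}$.

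### The single layer potential

Let $\mathsf tu=(|D|^{m-1-k}\partial_t^ku(\cdot,0))_{k=0}^{m-1}$, where $|D|=(-\Delta_x)^{1/2}$. Modulo constants, $\mathsf tu$ and $\operatorname{Tr}u$ are obtained from each other by matrices of iterated Riesz transforms. The map $\mathsf t$ sends $\dot H^m(\mathbb H)$ onto $\dot H^{1/2}(\mathbb R^n;\mathbb C^m)$. The Neumann datum $\mathsf Mu\in\dot H^{-1/2}$ of an energy solution is defined by $\mathfrak a(u,\varphi)=\langle\mathsf Mu,\mathsf t\varphi\rangle$.

For $\mathbf g\in\dot H^{-1/2}$, define $\mathcal S\mathbf g\in\dot H^m(\mathbb R^{n+1})$ by

$$\int_{\mathbb R^{n+1}}\langle A\nabla^m\mathcal S\mathbf g,\nabla^m\varphi\rangle=\langle\mathbf g,\mathsf t\varphi\rangle.$$

Thus $\mathbf g$ is the sum of the Neumann data of $\mathcal S\mathbf g$ in the two half-spaces. Under (1.1), $K=\mathsf t\mathcal S:\dot H^{-1/2}\to\dot H^{1/2}$ is a self-adjoint isomorphism by Lax–Milgram. Every energy solution equals $\mathcal SK^{-1}\mathsf tu$ modulo polynomials.

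We use the following bounds of Barton, Hofmann and Mayboroda, collected in [BHM3, §1.2]. They hold in both half-spaces for all bounded elliptic $t$-independent $A$, self-adjoint or not, and all $p$ near $2$. The range of $p$ and the constants are uniform under uniform ellipticity bounds.

$$\|\tilde N(\nabla^m\mathcal S\mathbf g)\|_p+\|\mathcal A(t\partial_t\nabla^m\mathcal S\mathbf g)\|_p\lesssim\|\mathbf g\|_p,\tag{2.1}$$

$$\|\tilde N(\nabla^{m-1}\mathcal S\mathbf g)\|_p+\|\mathcal A(t\nabla^m\mathcal S\mathbf g)\|_p\lesssim\||D|^{-1}\mathbf g\|_p.\tag{2.2}$$

In (2.2), $\mathcal S\mathbf g$ is normalized so that its Dirichlet datum is in $L^p$.

### Two real-variable facts

Let $E(x,\ell)=(|\nabla^mu|^2)_{T(x,\ell)}^{1/2}$ and $E^*=\sup_{\ell\in3^{\mathbb Z}}E(\cdot,\ell)$. For $\frac{2n}{n+1}<p\le2$,

$$\|q\|_p\lesssim\|E^*\|_p\approx\|\tilde N(\nabla^mu)\|_p.\tag{2.3}$$

Clearly $\tilde N(\nabla^mu)\lesssim E^*$. Conversely, let $\frac{2n}{n+1}<r<p$. Split $T(x,\ell)$ into layers of Whitney boxes and use $\ell^r\subset\ell^2$ on each layer. This gives

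$$E(x,\ell)^2\lesssim\sum_{j\ge0}2^{-j+jn(2/r-1)}M_r(\tilde N\nabla^mu)(x)^2,$$

and the series converges. Finally, $q$ is the distributional limit of $h^{-1}\int_0^h\nabla_x\nabla^{m-1}u\,dt$, whose $L^p$ norm is at most $C\|E(\cdot,h)\|_p$.

Next, for $F,G\ge0$ and $0<s<1$, integration against $\lambda^{s-1}d\lambda$ shows that

$$|\{F>\lambda\}|\lesssim\frac1\lambda\int\min(G,\lambda)\ \text{ for all }\lambda>0\quad\Longrightarrow\quad\|F\|_s\lesssim\|G\|_s.\tag{2.4}$$

The quantity $\lambda^{-1}\int\min(G,\lambda)$ dominates $|\{G>\lambda\}|$. To apply (2.4) it therefore suffices to estimate $|\{F>\lambda,\ G\le\lambda\}|$.

### Translation in $t$

For real $\eta\in C_c^\infty(\overline{\mathbb H})$, put

$$B_\eta(u,w)=\int_{\mathbb H}\langle A\nabla^mu,\nabla^m(\eta w)-\eta\nabla^mw\rangle,\qquad \mathcal J_\eta(u)=\int_{\mathbb H}\partial_t\eta\;e(u)-2\operatorname{Re}B_\eta(u,\partial_tu).$$

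Only derivatives of $w$ of order at most $m-1$ occur in $B_\eta$. So $\mathcal J_\eta$ is a bounded quadratic form on $H^m$ of any box containing $\operatorname{supp}\eta$. Fix a smooth $\chi\ge0$ with $\chi(t)=1$ for $t\le1/2$ and $\chi(t)=0$ for $t\ge1$. The next lemma uses Savaré's translation method [Sa].

**Lemma 2.1.** *Let $u\in H^m(T(0,3))$ be a solution clamped on $Q(0,3)$, and let $\mathcal E=\int_{T(0,2)}|\nabla^mu|^2$. For $0<h\le1$,*

$$\frac1h\int_{Q(0,1)\times(0,h)}|\nabla^mu|^2\lesssim\mathcal E\lesssim\int_{T(0,3)}|\nabla^{m-1}u|^2.\tag{2.5}$$

*If $\eta=\phi(x)\chi(t)$, with $\phi\ge0$ smooth and supported in $\overline{Q(0,1)}$, then for $0<h\le1/2$,*

$$\frac1h\int_0^h\!\!\int\phi\,e(u)\le\mathcal J_\eta(u)+C_\phi h^{1/2}\mathcal E.\tag{2.6}$$

*In particular $\mathcal J_\eta(u)\ge0$.*

*Proof.* Extend $u$ by zero to $t<0$. Put $u_h(x,t)=u(x,t-h)$ and $w_h=u-u_h$. By (1.1),

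$$2\operatorname{Re}\langle A\nabla^mu,\nabla^mw_h\rangle=e(w_h)+e(u)-e(u_h).$$

For any cutoff $\eta$ supported in $\overline{T(0,2)}$, testing the equation with $\eta w_h$ therefore gives

$$\int\eta\,e(w_h)=\int[\eta(x,t+h)-\eta(x,t)]\,e(u)-2\operatorname{Re}B_\eta(u,w_h).\tag{2.7}$$

Lower derivatives of a clamped function are controlled by integration in $t$, so $\|w_h\|_{H^{m-1}(T(0,2))}\lesssim h\mathcal E^{1/2}$. Taking $\eta\ge0$ equal to $1$ on $T(0,1)$, we obtain $\|w_h\|^2_{H^m(T(0,1))}\lesssim h\mathcal E$. Since $w_h=u$ for $t<h$, this and Caccioppoli give (2.5).

It follows that $w_h-h\partial_tu=-\int_0^h\partial_tw_s\,ds$ has norm $O(h^{3/2}\mathcal E^{1/2})$ in $H^{m-1}(T(0,1))$. Inserting this in (2.7), with $\eta=\phi\chi$, gives (2.6). ∎

## 3. Homogenization at most locations and scales

In §§3–5, scales belong to $3^{\mathbb Z}$. Call $\gamma(x,\ell)\ge0$ *Carleson* if $\sum_{\ell\le R}\int_{Q(y,R)}\gamma(x,\ell)\,dx\le CR^n$ for all $y$ and $R$.

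**Proposition 3.1.** *There are Hermitian matrices $\Lambda^{-1}\le\bar A(x,\ell)\le\Lambda$ and a function $\Gamma$, with $\Gamma^2$ Carleson with constant $C(n,m,\Lambda)$, such that*

$$|\bar A(x,\ell)-\bar A(x,\ell/3)|\lesssim\Gamma(x,\ell).$$

*Moreover, for every solution $u\in H^m(U)$ in $U=T(x,\ell)$ and every Lipschitz $\Phi$,*

$$\big|\big(\langle(A-\bar A(x,\ell))\nabla^mu,\Phi\rangle\big)_U\big|\lesssim\Gamma(x,\ell)\,E(x,\ell)\,(\|\Phi\|_\infty+\ell\|\nabla\Phi\|_\infty).\tag{3.1}$$

The proof uses the dual subadditive quantities of Armstrong–Smart and Armstrong–Kuusi–Mourrat [AS, AKM]. No probabilistic assumption is needed.

*Proof.* **Two variational problems.** Let $U\subset\mathbb R^{n+1}$ be a cube and let $\xi,\zeta$ be symmetric $m$-tensors. Let $v_{U,\xi}$ minimize $(e(v))_U$ over $P_\xi+H_0^m(U)$, where $\nabla^mP_\xi=\xi$. Write the minimum as $\langle\mathbf a(U)\xi,\xi\rangle$. Let $w_{U,\zeta}$ maximize $(2\operatorname{Re}\langle\zeta,\nabla^mw\rangle-e(w))_U$ over $H^m(U)$. Write the maximum as $\langle\mathbf b(U)\zeta,\zeta\rangle$.

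Both extremals are solutions, and $\Lambda^{-1}\le\mathbf a,\mathbf b\le\Lambda$. We have $(\nabla^mv_{U,\xi})_U=\xi$ and $(\nabla^mw_{U,\zeta})_U=\mathbf b\zeta$. The Euler–Lagrange equations give

$$(e(v_{U,\xi}-w_{U,\zeta}))_U=\langle\mathbf a\xi,\xi\rangle-2\operatorname{Re}\langle\zeta,\xi\rangle+\langle\mathbf b\zeta,\zeta\rangle\ge\langle(\mathbf a-\mathbf b^{-1})\xi,\xi\rangle,\tag{3.2}$$

with equality when $\zeta=\mathbf b^{-1}\xi$. In particular $\mathbf a\ge\mathbf b^{-1}$. Put $\bar A(U)=\mathbf b^{-1}$ and $\delta(U)=|\mathbf a-\mathbf b^{-1}|$. For any solution $u\in H^m(U)$,

$$\big(\langle A\nabla^mu,\nabla^m(v_{U,\xi}-w_{U,\zeta})\rangle\big)_U=\langle(A\nabla^mu)_U,\xi\rangle-\langle(\nabla^mu)_U,\zeta\rangle.$$

Taking $\zeta=\mathbf b^{-1}\xi$ yields

$$|((A-\bar A(U))\nabla^mu)_U|\lesssim\delta(U)^{1/2}(|\nabla^mu|^2)_U^{1/2}.\tag{3.3}$$

By $t$-independence, $\mathbf a$, $\mathbf b$ and $\delta$ depend only on the base $Q(x,\ell)$ of $U$. We regard them as functions of $(x,\ell)$.

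**Subadditivity.** Let $\mathbb E_j$ denote the average over the triadic subcubes $U'\subset U$ of generation $j$. The functions $v_{U',\xi}$ glue to a competitor on $U$, and $w_{U,\zeta}$ restricts to a competitor on each $U'$. Hence

$$\mathbb E_j(e(v_{U,\xi}-v_{U',\xi}))_{U'}=\langle(\mathbb E_j\mathbf a(U')-\mathbf a(U))\xi,\xi\rangle,$$

$$\mathbb E_j(e(w_{U,\zeta}-w_{U',\zeta}))_{U'}=\langle(\mathbb E_j\mathbf b(U')-\mathbf b(U))\zeta,\zeta\rangle.$$

Put $F=\operatorname{tr}(\mathbf a+\mathbf b+\mathbf b^2)$ and $\tau_j(U)=\mathbb E_jF(U')-F(U)$. The two matrix differences above are nonnegative, and so is $\operatorname{tr}[\mathbf b(U)(\mathbb E_j\mathbf b(U')-\mathbf b(U))]$. Thus $\tau_j(U)$ dominates both differences, as well as $\mathbb E_j|\mathbf b(U')-\mathbf b(U)|^2$.

Since $F$ is bounded, telescoping gives $\sum_{k\ge0}\mathbb E_k\tau_j(U')\le Cj$ for every $U$. Integrate this over $U=T(z,R)$, $z\in Q(y,2R)$. We find that $\tau_j$ is Carleson with constant $Cj$.

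**The gap $\delta$ is Carleson.** Rescale $U$ to side $1$. Expanding $\Phi$ in triadic martingale differences and using Poincaré's inequality gives, for $s=1,2$,

$$\Big|\int_U\langle\Psi,\Phi\rangle\Big|\lesssim\|\Phi\|_{W^{1,s'}(U)}\sum_{j\ge0}3^{-j}\big(\mathbb E_j|(\Psi)_{U'}|^s\big)^{1/s}.\tag{3.4}$$

Let $|\xi|=1$, $\zeta=\mathbf b(U)^{-1}\xi$ and $z=v_{U,\xi}-w_{U,\zeta}$. The mean of $\nabla^m(v_{U',\xi}-w_{U',\zeta})$ over $U'$ is $(\mathbf b(U)-\mathbf b(U'))\zeta$. Consequently $\mathbb E_j|(\nabla^mz)_{U'}|^2\lesssim\tau_j(U)$.

Let $U^\circ$ be the central child of $U$. The Caccioppoli, Poincaré and Nečas inequalities, followed by (3.4) with $s=2$, give

$$\|\nabla^mz\|_{L^2(U^\circ)}\lesssim\|\nabla^{m-1}z-(\nabla^{m-1}z)_U\|_{L^2(U)}\lesssim\|\nabla^mz\|_{H^{-1}(U)}\lesssim\sum_j3^{-j}\tau_j(U)^{1/2}.$$

On $U^\circ$, the difference between $z$ and $v_{U^\circ,\xi}-w_{U^\circ,\zeta}$ has energy $O(\tau_1(U))$. So (3.2) on $U^\circ$ gives $\delta(x,\ell/3)\lesssim\sum_j3^{-j}\tau_j(x,\ell)$. Hence $\delta$ is Carleson.

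**Conclusion.** The function $\Gamma(U)^2=\sum_{j\ge0}3^{-j}(\mathbb E_j\delta(U')+\tau_j(U))$ is Carleson, and it dominates $c|\bar A(U)-\bar A(U^\circ)|^2$. Let $\Psi=(A-\bar A(U))\nabla^mu$. By (3.3) on each $U'$ and Cauchy–Schwarz,

$$\mathbb E_j|(\Psi)_{U'}|\lesssim(\mathbb E_j\delta(U')+\tau_j(U))^{1/2}(|\nabla^mu|^2)_U^{1/2}.$$

Now (3.4) with $s=1$ gives (3.1). ∎

## 4. Control of the Neumann data

**Proposition 4.1.** *If $\frac{2n}{n+1}<p<2$, every energy solution satisfies $\|\mathsf Mu\|_p\lesssim\|E^*\|_p$.*

*Proof.* Choose a real even $\psi$ with $\hat\psi\in C_c^\infty(\mathbb R^n\setminus\{0\})$ and $\sum_\ell\hat\psi(\ell\xi)^2=1$. Put $\psi_\ell=\ell^{-n}\psi(\cdot/\ell)$.

Fix $(x,\ell)$ and a unit vector $\mathbf c\in\mathbb C^m$. Let $\varphi$ be the energy solution for the constant matrix $\bar A=\bar A(x,\ell)$ with $\mathsf t\varphi=\psi_\ell(\cdot-x)\mathbf c$. It is obtained by Fourier transformation in $x$. The datum has frequencies in an annulus, so after rescaling $(x,\ell)$ to $(0,1)$, $\varphi$ is a Schwartz function on $\overline{\mathbb H}$. Its Neumann datum for $\bar A$ is $|D|\mathfrak m(D)\mathsf t\varphi$, where $\mathfrak m$ is homogeneous of degree zero and smooth away from $0$. All bounds are uniform, because $\bar A$ ranges over a compact set of elliptic matrices. We have

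$$\langle\psi_\ell*\mathsf Mu(x),\mathbf c\rangle=\int_{\mathbb H}\langle(A-\bar A)\nabla^mu,\nabla^m\varphi\rangle+\langle|D|\mathsf tu,\mathfrak m(D)\mathsf t\varphi\rangle.\tag{4.1}$$

The last term is at most $CM(\psi_\ell*|D|\mathsf tu)(x)$. By the Fefferman–Stein and Littlewood–Paley inequalities, its $L^p(\ell^2)$ norm is at most $C\|q\|_p$.

For the first term, write $\nabla^m\varphi=\sum_{i\ge0}\Phi_i$, where $\Phi_i$ is supported in $\overline{T(x,3^i\ell)}$ and

$$\|\Phi_i\|_\infty+3^i\ell\|\nabla\Phi_i\|_\infty\lesssim3^{-i}(3^i\ell)^{-n-1}.$$

Put $E^\sharp(x,\ell)=\sup_{R\ge\ell}E(x,R)$. By both parts of Proposition 3.1, the first term in (4.1) is at most

$$C\sum_{i\ge0}3^{-i}E(x,3^i\ell)\sum_{k=0}^i\Gamma(x,3^k\ell)\lesssim\sum_{k\ge0}3^{-k}(\Gamma E^\sharp)(x,3^k\ell).$$

Its square sum over $\ell$ is therefore at most $CF(x)$, where $F(x)=\sum_\ell(\Gamma E^\sharp)(x,\ell)^2$.

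We have $E^\sharp(x,\ell)\le E^*(x)$, and $E^\sharp(x,\ell)\lesssim E^*(y)$ for $y\in Q(x,\ell)$. Carleson's lemma thus gives

$$\int_{\{(E^*)^2\le\lambda\}}F\le\int\sum_\ell\Gamma^2\min((E^\sharp)^2,\lambda)\lesssim\int\min((E^*)^2,\lambda).$$

By (2.4), $\|F\|_{p/2}\lesssim\|E^*\|_p^2$. The Littlewood–Paley theorem and (2.3) finish the proof. ∎

## 5. A Rellich estimate for $p<2$

**Proposition 5.1.** *Let $\frac{8n}{4n+1}<p<2$ and $\epsilon>0$. Every energy solution with $E^*\in L^p$ satisfies*

$$\|E^*\|_p\le\epsilon\|\mathcal A(t\partial_t\nabla^mu)\|_p+C_\epsilon\|q\|_p.$$

*Proof.* By Proposition 4.1 there is $g$ with $\|g\|_p\lesssim\|E^*\|_p$ and $\mathfrak a(u,\varphi)=\int\langle g,\operatorname{Tr}\varphi\rangle$ for all test functions $\varphi$. Fix $\frac{2n}{n+1}<r<p$. For a large constant $C_0$, put

$$H=M_rq+M_rg+E^*,\qquad G=C_0H\,M_rq.$$

Then $\|G\|_{p/2}\lesssim\|q\|_p\|E^*\|_p$.

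**Step 1: the Rellich distribution.** For real $\phi\in C_c^\infty(\mathbb R^n)$ and $\eta=\phi\chi$, define

$$\langle\mathcal R,\phi\rangle=\mathcal J_\eta(u)+2\operatorname{Re}\int_{t=0}\langle g,\nabla^{m-1}(\eta\,\partial_tu)-\eta\nabla^{m-1}\partial_tu\rangle.\tag{5.1}$$

The commutator contains only derivatives of $u$ of order at most $m-1$. Their traces lie in $W^{1,r}_{\rm loc}\subset L^{r'}_{\rm loc}$, so $\mathcal R$ is a real distribution. It has two invariance properties.

First, $\chi$ may be replaced by any cutoff equal to $1$ near $0$. Indeed, if $\eta$ vanishes near $t=0$, testing the equation with $\eta\,\partial_tu$ gives $\mathcal J_\eta(u)=0$. So the construction commutes with rescaling.

Second, $u$ may be replaced by $u-P$ for any polynomial $P$ of degree at most $m-1$. This adds $2\operatorname{Re}\mathfrak a(u,\eta\,\partial_tP)$ to the first term of (5.1) and subtracts the same quantity from the second.

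**Step 2: local estimates.** Let $\omega_j$, $j\in\mathbb Z$, be independent and uniformly distributed on $[-1,1]^n$. From now on $\phi$ is the density of $\sum_{j\ge1}3^{-j}\omega_j$. It is smooth, even, supported in $\overline{Q(0,1)}$, and equal to $(3/2)^n$ on $Q(0,1/3)$. Put $\phi_\ell=\ell^{-n}\phi(\cdot/\ell)$ and $\mathcal R_\ell=\mathcal R*\phi_\ell$.

We claim that, for $|x-y|_\infty\le4\ell$ and all sufficiently small $h$,

$$-G(x)\le\mathcal R_\ell(y)\le CH(x)^2,\tag{5.2}$$

$$\frac1{h\ell}\int_0^{h\ell}\!\!\!\int\phi_\ell(\cdot-y)|\nabla^mu|^2\le C\mathcal R_\ell(y)+\frac ChG(x)+\frac{Ch^{1/4}}{\ell^{n+1/4}}\int_{T(y,3\ell)}t^{5/4}|\partial_t\nabla^mu|^2,\tag{5.3}$$

with $C$ independent of $h$.

We may take $y=0$ and $\ell=1$. Put $\kappa=\|q\|_{L^r(Q(0,4))}\lesssim M_rq(x)$. Subtract a polynomial so that the traces of $\nabla^ku$, $k<m$, have mean zero on $Q(0,4)$. Then $\partial_t^ku(\cdot,0)$ has norm $O(\kappa)$ in $W^{m-k,r}(Q(0,4))$, which embeds in $H^{m-k-1/2}(Q(0,4))$. Cut off these data and solve the energy Dirichlet problem. This gives a splitting into solutions,

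$$u=u_1+u_2,\qquad\|u_1\|_{H^m(T(0,3))}\lesssim\kappa,\qquad u_2\text{ clamped on }Q(0,3).$$

The boundary term in (5.1) is $O(\kappa M_rg(x))$, and $\|u_2\|_{H^m(T(0,1))}\lesssim H(x)$. Hence

$$|\mathcal R_1(0)-\mathcal J_\eta(u_2)|\le G(x)$$

if $C_0$ is large. Since $0\le\mathcal J_\eta(u_2)\lesssim H(x)^2$, (5.2) follows.

Let $I$ be the left side of (5.3), and let $V=\partial_t\nabla^{m-1}u$. Apply Lemma 2.1 to $u_2$, and bound $\nabla^{m-1}u_2$ by integrating in $t$. We get

$$I\le C\mathcal J_\eta(u_2)+Ch^{-1}\kappa^2+Ch^{1/2}\int_{T(0,3)}|V|^2.\tag{5.4}$$

We also have

$$\int_{T(0,3)}|V|^2\lesssim I+h^{-1/4}\int_{T(0,3)}t^{5/4}|\nabla V|^2.\tag{5.5}$$

To see this, let $\bar V(t)=\int\phi V(\cdot,t)$. There is $t\in(h/2,h)$ with $|\bar V(t)|^2\le2I$. Integrating $\bar V'$ and using Cauchy–Schwarz bounds $|\bar V|^2$ on $[1,3]$ by the right side of (5.5). Poincaré's inequality in $x$ then controls $V$ on $Q(0,3)\times(1,3)$. Hardy's inequality $\int_0^3|V|^2dt\lesssim\int_1^3|V|^2dt+\int_0^3t^2|\partial_tV|^2dt$ gives (5.5).

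Insert (5.5) in (5.4) and absorb $Ch^{1/2}I$. This proves (5.3).

**Step 3: a martingale bounded below.** This step uses the idea of Burkholder's one-sided maximal inequality [Bu]. On the product of $\mathbb R^n$ with the probability space, put

$$X_k=x+\sum_{j>k}3^{-j}\omega_j,\qquad Z_k=\mathcal R_{3^{-k}}(X_k),\qquad G_k=\inf_{|z-X_k|_\infty<3^{-k}}G(z).$$

By (5.2), $|\mathcal R_\ell(y)|\lesssim\inf_{Q(y,\ell)}H^2$. So $\|\mathcal R_\ell\|_1\lesssim\ell^{n-2n/p}\|H\|_p^2$. Thus $Z_k$ is integrable, and $\|Z_k\|_1\to0$ as $k\to-\infty$.

By translation invariance, $(X_k,(\omega_j)_j)$ has law $dx\otimes\mathbb P$. Also $X_{k+1}=X_k-3^{-k-1}\omega_{k+1}$, and $\phi_{3^{-k}}$ is the convolution of $\phi_{3^{-k-1}}$ with the law of $3^{-k-1}\omega_{k+1}$. Therefore $Z_k$ is a martingale for the filtration generated by $(X_j)_{j\le k}$. Moreover $Z_{k+1}\ge-G_k$ by (5.2), and $G_k\le G(x)$.

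Fix $\lambda>0$ and $k_0<k_1$. Let $\tau$ be the first $k\in[k_0,k_1]$ with $Z_k>\lambda$ or $G_k>\lambda$, and let $\tau=k_1$ if there is none. If $\tau>k_0$, then $Z_\tau\ge-\min(G(x),\lambda)$. Since $\int Z_\tau=\int Z_{k_0}$,

$$\int(Z_\tau)_+\le2\|Z_{k_0}\|_1+\int\min(G,\lambda).$$

If $G(x)\le\lambda$ and $\max_{k_0\le k\le k_1}Z_k>\lambda$, then $Z_\tau>\lambda$. Let $k_0\to-\infty$ and $k_1\to\infty$, and apply (2.4). For $Z^*=\sup_k(Z_k)_+$ we obtain

$$\|Z^*\|_{L^{p/2}(dx\otimes\mathbb P)}\lesssim\|G\|_{p/2}.\tag{5.6}$$

**Step 4: conclusion.** Take a small $h\in3^{\mathbb Z}$ with $h\le1/81$. For a triadic cube $Q\subset\mathbb R^n$ with center $x_Q$, let $\ell_Q$ be $81$ times its side. Put

$$\sigma_Q=(|\nabla^mu|^2)_{3Q\times(0,h\ell_Q)},\qquad o_Q=\frac{C_1h^{1/4}}{\ell_Q^{n+1/4}}\int_{T(x_Q,4\ell_Q)}t^{5/4}|\partial_t\nabla^mu|^2.$$

Let $x\in Q$ and $\ell_Q=3^{-k}$. With probability $3^{-n}$ we have $|X_k-x|_\infty\le\ell_Q/9$, and then $3Q\subset Q(X_k,\ell_Q/3)$. On this event, (5.3) gives $\sigma_Q-o_Q\le CZ^*+Ch^{-1}G(x)$, provided $C_1$ is large. So (5.6) implies

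$$\|Y\|_{p/2}\lesssim h^{-1}\|G\|_{p/2},\qquad\text{where } Y(x)=\sup_{Q\ni x}(\sigma_Q-o_Q)_+.$$

The function $d_Q=E(\cdot,h\ell_Q)^21_Q$ satisfies $d_Q\lesssim h^{-n}\sigma_Q$ and $\int d_Q\le3^n\sigma_Q|Q|$. Hence

$$(E^*)^2\le Ch^{-n}Y+F,\qquad F=\sum_{Q:\,\sigma_Q\le2o_Q}d_Q.$$

Put $O=\sum_Qo_Q1_Q$ and $O_Q=\sum_{Q'\supseteq Q}o_{Q'}$. Only cubes with $O_Q\le\lambda$ meet $\{O\le\lambda\}$, so

$$\int_{\{O\le\lambda\}}F\lesssim\sum_{O_Q\le\lambda}o_Q|Q|\le\int\min(O,\lambda).$$

By (2.4), $\|F\|_{p/2}\lesssim\|O\|_{p/2}$, uniformly in $h$. Summing over scales,

$$O(x)\lesssim h^{1/4}\iint_{\mathbb H}\Big(\frac t{t+|x-y|}\Big)^{n+1/4}|t\partial_t\nabla^mu|^2\frac{dy\,dt}{t^{n+1}}.$$

For $p\le2$, enlarging the aperture of $\mathcal A$ to $2^j$ multiplies its $L^p$ norm by at most $C2^{jn/p}$. Since $n+1/4>2n/p$, we conclude that

$$\|E^*\|_p^2\le Ch^{1/4}\|\mathcal A(t\partial_t\nabla^mu)\|_p^2+C_h\|q\|_p\|E^*\|_p.$$

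Choose $h$ small and apply Young's inequality. ∎

## 6. Proof of Theorem A

### Exponents near 2

Let $p<2$ be close to $2$. Put

$$\mathcal X=\dot H^{-1/2}\cap L^p,\qquad\mathcal Y=\{\mathbf f\in\dot H^{1/2}:|D|\mathbf f\in L^p\}.$$

For $\mathbf g\in\mathcal X$, apply Propositions 4.1 and 5.1 to $\mathcal S\mathbf g$ in both half-spaces. By (2.1),

$$\|\mathbf g\|_p\le C\epsilon\|\mathbf g\|_p+C_\epsilon\||D|K\mathbf g\|_p.$$

Taking $\epsilon$ small gives $\|\mathbf g\|_p\lesssim\||D|K\mathbf g\|_p$.

Let $K_\theta$ correspond to the coefficients $(1-\theta)I+\theta A$. We have shown that $K_\theta:\mathcal X\to\mathcal Y$ is bounded below, uniformly for $\theta\in[0,1]$. By (2.1) and (2.3), it is uniformly bounded for complex $\theta$ near $[0,1]$. Its pairings with test functions are holomorphic in $\theta$, so Cauchy's estimates show that it is norm continuous. Finally, $K_0=|D|^{-1}C$ for a constant positive definite matrix $C$, by Fourier transformation. The method of continuity shows that $K=K_1:\mathcal X\to\mathcal Y$ is onto.

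Thus $\|K^{-1}\mathbf k\|_p\lesssim\||D|\mathbf k\|_p$ for all $\mathbf k\in\mathcal Y$. With (2.1), this proves the estimate of part 2 for energy solutions. For $\mathbf f\in\dot H^{1/2}\cap L^{p'}$ and $\mathbf k\in\mathcal Y$,

$$|\langle K^{-1}\mathbf f,\mathbf k\rangle|=|\langle\mathbf f,K^{-1}\mathbf k\rangle|\lesssim\|\mathbf f\|_{p'}\||D|\mathbf k\|_p.$$

So $\||D|^{-1}K^{-1}\mathbf f\|_{p'}\lesssim\|\mathbf f\|_{p'}$. With (2.2), this proves the estimate of part 1 for energy solutions and all exponents $p_0>2$ close to $2$.

### The range $2<p<2^*$

We follow Shen's method [Sh], using the following case of [AM, Theorem 3.1]. Let $1\le p_0<p<s<\infty$ and $0\le F\in L^{p_0}$. Suppose that on each cube $Q$ we have $F\le F_1+F_2$, with $F_i\ge0$ and

$$(F_1^{p_0})_Q\lesssim(|f|^{p_0})_{20Q},\qquad(F_2^s)_Q^{1/s}\lesssim(F^{p_0}+|f|^{p_0})_{20Q}^{1/p_0}.$$

Then $\|F\|_p\lesssim\|f\|_p$.

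Let $\mathcal Tu=\tilde N(\nabla^{m-1}u)+\mathcal A(t\nabla^mu)$. Let $u$ be an energy solution with $f=\operatorname{Tr}u\in L^{p_0}\cap L^p$, and fix $s\in(p,2^*)$. Given $Q$, subtract a polynomial of degree at most $m-2$ so that the traces of $\nabla^ku$, $k\le m-2$, have mean zero on $20Q$. Cutting off the data gives a splitting

$$u=u_1+u_2,\qquad u_2\text{ clamped on }10Q,\qquad\|\operatorname{Tr}u_1\|_\rho\lesssim\|f\|_{L^\rho(20Q)}\quad(1<\rho<\infty),\tag{6.1}$$

where $u_1$ is an energy solution. Take $F=\mathcal Tu$ and $F_i=\mathcal Tu_i$. The first hypothesis follows from the estimate at $p_0$. For the second, it suffices to show, when $Q=Q(0,1)$, that

$$\|\mathcal Tu_2\|_{L^s(Q)}\lesssim N:=\|\mathcal Tu_2\|_{L^2(20Q)}.$$

The contribution of scales at least $1$ is $O(N)$ pointwise on $Q$, by averaging over the vertex of the cone. The rest is at most $C\sum_{j\ge0}b_j$, where $b_j(x)^2$ is the mean of $|\nabla^{m-1}u_2|^2+|t\nabla^mu_2|^2$ over $Q(x,2^{1-j})\times(0,2^{-j})$. By (2.5) and integration in $t$,

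$$\int_{Q(0,3)\times(0,h)}\big(|\nabla^{m-1}u_2|^2+|t\nabla^mu_2|^2\big)\lesssim h^3\int_{T(0,9)}|\nabla^{m-1}u_2|^2\lesssim h^3N^2.\tag{6.2}$$

So $\|b_j\|_{L^2(Q)}\lesssim2^{-j}N$ and $\|b_j\|_{L^\infty(Q)}\lesssim2^{-j+jn/2}N$. Hence $\|b_j\|_{L^s(Q)}\lesssim2^{-j(1-n/2+n/s)}N$, which is summable because $s<2^*$.

This proves $\|\mathcal Tu\|_p\lesssim\|f\|_p$. Approximation in $L^p\cap\dot H^{1/2}$ removes the assumption $f\in L^{p_0}$.

### Existence and uniqueness

Existence in both parts follows by density. The boundary convergence in part 1 holds for energy solutions, as it does for any Sobolev trace. It passes to the limit by the maximal estimate.

For uniqueness in part 2, suppose that $\tilde N(\nabla^mu)\in L^p$ and $q=0$. By (2.3), $u$ is locally $H^m$ up to the boundary and $E(0,R)\lesssim R^{-n/p}$. After subtracting a polynomial, $u$ is clamped on $\mathbb R^n$. For fixed $h$, (2.5) gives

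$$\int_{Q(0,R)\times(0,h)}|\nabla^mu|^2\lesssim hR^{n-2n/p}\to0\qquad(R\to\infty).$$

For uniqueness in part 1, suppose that $\tilde N(\nabla^{m-1}u)\in L^p$ and the boundary values vanish. Put $u^\delta=u(\cdot,\cdot+\delta)$. For $j\le m$, the mean of $|\nabla^ju|^2$ on an interior horizontal cube is bounded by its mean on a surrounding solid cube [BHM1, Lemma 3.2]. With the Caccioppoli and Sobolev inequalities and $p<2^*$, this gives

$$\|\operatorname{Tr}u^\delta\|_p\lesssim\big\|(|\nabla^{m-1}u|^2)^{1/2}_{W(\cdot,4\delta/3)}\big\|_p.$$

The right side tends to $0$ with $\delta$, by dominated convergence.

Split $u^\delta$ as in (6.1), with $Q=Q(0,R)$. Then $\|\tilde N(\nabla^{m-1}u_1)\|_p\lesssim\|\operatorname{Tr}u^\delta\|_p$. For fixed $h$, the rescaled form of (6.2) gives

$$\int_{Q(0,R)\times(0,h)}|\nabla^{m-1}u_2|^2\lesssim h^3R^{n-2-2n/p}\to0\qquad(R\to\infty).$$

Letting $R\to\infty$ and then $\delta\to0$ shows that $\nabla^{m-1}u=0$. ∎

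## 7. Proof of Theorem B

We construct a nonzero bounded solution, homogeneous of imaginary degree, with zero Dirichlet data.

### Step 1: reduction to an ordinary differential equation

Let $\zeta=1+i$ and $D(s)=(s-\zeta)(s-\bar\zeta)=s^2-2s+2$. For $\beta\in\mathbb R$ and $\gamma,\mu\in\mathbb C$ with $\operatorname{Re}\gamma\ne-1$, put

$$\mathsf Pf=(Df')'+(i\beta-\gamma s)f'+\mu f,\qquad\mathsf P^\dagger W=DW''+(i\beta+\bar\gamma s)W'+\bar\mu W.$$

Let $\nu=\operatorname{Im}(\gamma+\mu)/(1+\operatorname{Re}\gamma)$. Define $\mathsf P_0$ and $\mathsf P_0^\dagger$ by the same formulas, with $(D,\beta,\gamma,\mu)$ replaced by $(1+s^2,\ 0,\ 3+2i\nu,\ i\nu(i\nu+2)-8)$. For either pair, direct expansion gives

$$(\mathsf Pf)\,\overline{W'}+f'\,\overline{\mathsf P^\dagger W}=(Df'\overline{W'}+\mu f\overline W)'.\tag{7.1}$$

Identify $\mathbb R^4$ with $\mathbb C^2$. Put $r=|x|$, $s=t/r$ and $Y=(x_1+ix_2)^2/r^2$. Let $\mathbf e=x/r$ and $\mathbf j=ix/r$, regarded as real unit vectors. For $u=U(r,t)Y$, the Hessian of $u$ in the directions $\mathbf e,e_t$ has entries $U_{rr}Y$, $U_{rt}Y$, $U_{tt}Y$. Also

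$$\nabla^2u(\mathbf j,e_t)=\frac{2iU_t}rY,\qquad\nabla^2u(\mathbf j,\mathbf e)=2i\Big(\frac{U_r}r-\frac U{r^2}\Big)Y,$$

$$\nabla^2u(\mathbf j,\mathbf j)=\Big(\frac{U_r}r-\frac{4U}{r^2}\Big)Y,\qquad\Delta_xu=\Big(U_{rr}+\frac{3U_r}r-\frac{8U}{r^2}\Big)Y.$$

Take real linear combinations of these expressions. Whenever $\beta'\in\mathbb R$ and $\operatorname{Im}(\gamma'+\mu')=0$, we obtain a *real* symmetric matrix $B(x)$, smooth and homogeneous of degree zero, such that

$$B:\nabla^2u=\Big(U_{rr}+2U_{rt}+2U_{tt}+\frac{\gamma'}rU_r+\frac{i\beta'}rU_t+\frac{\mu'}{r^2}U\Big)Y.$$

Choose $\beta'=\beta-2\nu$, $\gamma'=\gamma-2i\nu$ and $\mu'=\mu+i\nu(i\nu+1-\gamma)$. The definition of $\nu$ says exactly that $\operatorname{Im}(\gamma'+\mu')=0$. Substitution gives

$$B:\nabla^2(r^{i\nu}f(s)Y)=r^{i\nu-2}(\mathsf Pf)Y.$$

This operator is built from $r$, $\partial_r$, $\partial_t$, the spherical Laplacian and the generator of $x\mapsto e^{i\theta}x$. The function $Y$ is an eigenfunction of the last two. The adjoint can therefore be computed with the measure $r^3dr\,dt$, and it sends $r^{i\nu-2}W(s)Y$ to $r^{i\nu-4}(\mathsf P^\dagger W)Y$. The same formulas hold for $\Delta$, with $\mathsf P_0$ and $\mathsf P_0^\dagger$.

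For $\epsilon>0$, the real matrix $A=B\otimes B+\epsilon I$ satisfies (1.1) for some $\Lambda$. The function $u_0=r^{i\nu}f(t/r)Y$ solves $Lu_0=0$ for $r>0$ if and only if

$$\mathsf P^\dagger\mathsf Pf+\epsilon\,\mathsf P_0^\dagger\mathsf P_0f=0.\tag{7.2}$$

We will find a nonzero solution that decays at infinity and has $f(0)=f'(0)=f''(0)=0$.

### Step 2: an explicit family

For $a>1$ and small $z\in\mathbb C$, take $\beta=4a$ and define $\alpha,\gamma,\mu$ by

$$2\alpha(z-\bar\zeta)+\bar\gamma z+i\beta=0,\qquad 2i(\alpha-1)+\bar\gamma\zeta+i\beta=0,\qquad\bar\mu=-(1+\alpha)(\alpha+\bar\gamma).$$

The linear system for $(\alpha,\bar\gamma)$ has determinant $2z-4\ne0$. The function

$$W_*(s)=(s-z)(s-\zeta)^\alpha$$

solves $\mathsf P^\dagger W_*=0$. Indeed, $(s-\zeta)^{1-\alpha}\mathsf P^\dagger W_*$ is a polynomial of degree at most two. The three equations imply that it vanishes at $z$, vanishes at $\zeta$, and has no quadratic term.

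At $z=0$ we have

$$\alpha=a(i-1),\qquad\bar\gamma=1+i(1-2a),\qquad\bar\mu=(a-1)(1-2a+i).$$

The exponents $k$ of $\mathsf P$ and $\mathsf P^\dagger$ at infinity then solve $k^2+i(1-2a)k+\mu=0$ and $k^2+i(1-2a)k+\bar\mu=0$, respectively. In each case the sum of the roots is imaginary. No root is imaginary, because $\operatorname{Im}\mu\ne0$. So each operator has one decaying and one growing exponent. The decaying solution of $\mathsf P^\dagger$ is $W_*$.

Still at $z=0$, we have $W_*'/W_*=1/s-as/D+ia(s-2)/D$. Hence $I(a)=\operatorname{Im}\int_0^\infty W_*'\overline{W_*}\,ds$ is a positive multiple of

$$\int_0^\infty\frac{s^2(s-2)}{D(s)}\exp\Big(-2a\int_0^s\frac{\sigma\,d\sigma}{D(\sigma)}\Big)ds.$$

As $a\downarrow1$ this integral tends to $+\infty$, since the integrand is comparable to $s^{1-2a}$ at infinity. For large $a$ it is negative, since the weight concentrates near $s=0$. Fix $1<a_1<a_2$ with $I(a_1)>0>I(a_2)$.

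### Step 3: perturbation to $\epsilon>0$

Let $a\in[a_1,a_2]$, and let $z$ and $\epsilon\ge0$ be small. Equation (7.2) is nonsingular on $[0,\infty)$ and regular singular at infinity. By Step 2 and continuity, two of its exponents have negative real part and two have positive real part. Its decaying solutions therefore form a two-dimensional space $\mathcal V$ that depends continuously on the parameters. For some $\kappa\in(0,1)$, they satisfy $(s\partial_s)^jf=O(s^{-\kappa})$ at infinity, for every $j$.

Write $W=\mathsf Pf$ and $W_0=\mathsf P_0f$. We claim that there is a unique $f\in\mathcal V$, continuous in the parameters, with

$$f(0)=0,\qquad2W'(0)+\epsilon W_0'(0)=1.\tag{7.3}$$

It suffices to show that at $\epsilon=z=0$ the homogeneous conditions force $f=0$. In that case $W$ is a multiple of $W_*$, and $W_*'(0)\ne0$, so $W=0$. Integrating (7.1) for the pair $f,W_*$ gives $f'(0)=0$. Since $\mathsf Pf=0$ and $f(0)=0$, we get $f=0$.

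For the solution (7.3), add (7.1) for $\mathsf P$ to $\epsilon$ times (7.1) for $\mathsf P_0$, and integrate. This gives

$$f'(0)=-\int_0^\infty\big(W\overline{W'}+\epsilon W_0\overline{W_0'}\big)\,ds.\tag{7.4}$$

Consider the map $(z,a)\mapsto(W(0),\operatorname{Im}f'(0))\in\mathbb C\times\mathbb R$. When $\epsilon=0$ we have $W=W_*/(2W_*'(0))$, so $W(0)=-z/2+O(|z|^2)$. When also $z=0$, (7.4) shows that $\operatorname{Im}f'(0)$ is a positive multiple of $I(a)$.

Fix a small $\rho>0$, and consider the box $|\operatorname{Re}z|,|\operatorname{Im}z|\le\rho$, $a_1\le a\le a_2$. Each of the three real components of the map has strictly opposite signs on the corresponding pair of faces. This persists for small $\epsilon>0$. By the Poincaré–Miranda theorem, the map has a zero in the box.

At this zero, $\xi=f'(0)$ is real, $2f''(0)+(i\beta-2)\xi=W(0)=0$, and $W_0(0)=f''(0)$. The real part of (7.4) reads

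$$\xi=\frac\epsilon2|W_0(0)|^2=\frac\epsilon8(4+\beta^2)\xi^2.$$

Since $\xi$ is bounded uniformly for small $\epsilon$, this forces $\xi=0$ when $\epsilon$ is small enough. Thus $f(0)=f'(0)=f''(0)=0$, and $f\ne0$ by (7.3). Fix these parameters.

### Step 4: failure of the estimates

For $k=0,1,2$,

$$|\nabla^ku_0|+t|\nabla^k\partial_tu_0|\lesssim r^{-k}\min\{(t/r)^{3-k},(r/t)^\kappa\}.\tag{7.5}$$

In particular $u_0\in H^2_{\rm loc}(\mathbb H)$. The axis $r=0$ has codimension four, hence zero $H^2$-capacity, so $u_0$ is a weak solution in all of $\mathbb H$. Put

$$v(x,t)=\partial_tu_0(x,t+1),\qquad w(x,t)=u_0(x,t+1)-u_0(x,t).$$

By (7.5), $\|\nabla^2u_0(\cdot,t)\|_2\lesssim1$ and $\|\nabla^2\partial_tu_0(\cdot,t)\|_2\lesssim1/t$. So $v$ and $w$ are energy solutions. Again by (7.5),

$$\operatorname{Tr}v\in L^2,\qquad\operatorname{Tr}w\in L^4,\qquad\nabla_x\operatorname{Tr}w\in L^2.$$

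The function $f$ is analytic, nonzero and decaying. So none of $\nabla u_0$, $\nabla^2u_0$, $\nabla\partial_tu_0$ vanishes on an open set. By homogeneity and (7.5),

$$\tilde N(\nabla v)(x)\gtrsim|x|^{-2}\ \text{ for large }|x|,\qquad\tilde N(\nabla^kw)(x)\gtrsim|x|^{-k}\ \text{ for small }|x|,\quad k=1,2.$$

Since $n=4$, the function $v$ violates $(D)_2$, and $w$ violates $(D)_4$ and $(R)_2$.

Theorem A gives $(D)_p$ for $2<p<4$. If $(D)_p$ held for some $p<2$ or $p>4$, interpolation with $(D)_3$ of the sublinear map $\mathsf tu\mapsto\tilde N(\nabla^{m-1}u)$ would give $(D)_2$ or $(D)_4$. ∎

## 8. Proof of Theorem C

We prove (1.2) for systems of all sizes, by induction on $m$.

**The case $m=1$.** Flattening $\Sigma$ preserves the hypotheses, so let $\Sigma=\mathbb R^n$. We use the following result of [AAM, AA], summarized in [Ro, §2]. For $g,\nabla f\in L^2$ there is a solution $u'$ off $\mathbb R^n$ with the prescribed jumps. It satisfies (1.2), and $\|\nabla u'(\cdot,t)\|_2$ is bounded and tends to $0$ as $|t|\to\infty$.

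The difference $Z=u-u'$ is a solution in all of $\mathbb R^{n+1}$. By Caccioppoli's inequality,

$$\int_{|t|<R}|\nabla\partial_tZ|^2\lesssim R^{-2}\int_{|t|<2R}|\nabla Z|^2=O(1/R).$$

So $\nabla Z$ is independent of $t$. It vanishes because $\liminf_{t\to\infty}\|\nabla Z(\cdot,t)\|_2=0$.

**Lowering the order.** Let $m\ge2$. For a field $\Phi$ with the same number of components as $\nabla u$, the tensor $\nabla^{m-1}\Phi$ has $m$ spatial indices. Let $\Pi$ be symmetrization in these indices, and let $\Pi^\perp=I-\Pi$. Define $w\in\dot H^{m-1}(\mathbb R^{n+1})$ by requiring, for all $\Phi$,

$$\int\langle\nabla^{m-1}w,\nabla^{m-1}\Phi\rangle=\int_\Sigma\langle g,\nabla^{m-2}\Phi\rangle-\int\langle A\nabla^mu,\nabla^{m-1}\Phi\rangle.$$

The right side vanishes when $\Phi$ is a gradient, so $\xi\cdot\hat w(\xi)=0$. Plancherel's theorem then gives

$$\int\langle\Pi\nabla^{m-1}w,\nabla^{m-1}\Phi\rangle=\frac1m\int\langle\nabla^{m-1}w,\nabla^{m-1}\Phi\rangle.$$

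Also $\Pi^\perp\nabla^mu=0$. Therefore the pair $(\nabla u,w)$ solves the transmission problem of order $2(m-1)$, with datum $(g,\delta g)$ and jump $(f,0)$, for the coefficients

$$A'(V,W)=\Big(A\Pi V+\frac5\delta\Pi^\perp V+\frac m{m-1}\Pi^\perp W,\ \ \delta A\Pi V+\delta W\Big).$$

These coefficients are bounded and $t$-independent. With $\delta=\Lambda^{-3}$, Young's inequality gives

$$\operatorname{Re}\langle A'(V,W),(V,W)\rangle\ge\frac1{2\Lambda}|\Pi V|^2+\frac1\delta|\Pi^\perp V|^2+\frac\delta4|W|^2.$$

The induction hypothesis yields (1.2).

**The Neumann estimate.** Suppose that $A=A^*$ and $u=0$ below $\Sigma$. Let $S_h=\{0<t-\psi(x)<h\}$. By density we may test with $u-u(\cdot,\cdot+h)$ above $\Sigma$. The algebraic identity used in Lemma 2.1 gives

$$\int_{S_h}e(u)\le2\operatorname{Re}\int_\Sigma\langle g,\nabla^{m-1}(u-u(\cdot,\cdot+h))\rangle\lesssim h^{1/2}\|g\|_2\|\nabla^mu\|_{L^2(S_h)}.$$

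Hence $h^{-1}\int_{S_h}|\nabla^mu|^2\lesssim\|g\|_2^2$ for every $h>0$. The functions $h^{-1}\int_0^h\nabla^{m-1}u(x,\psi(x)+s)\,ds$ therefore have gradients of $L^2$ norm at most $C\|g\|_2$. They converge to $f$ as $h\to0$, so $\|\nabla_{\tan}f\|_2\lesssim\|g\|_2$. ∎
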